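\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Life}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Coro}[Th]{Corollary}
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the regularity of the lifespan of the incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a singularity of the incompressible Euler equation on $\R^3$ can be unstable. For any $0<T_*<T$ there is a smooth initial velocity of finite energy which blows up exactly at time $T_*$ and is a limit, in every Sobolev space, of initial velocities whose solutions stay smooth up to time $T$. In particular the lifespan is discontinuous even in the $C^\infty$ topology. The smooth solutions converge on all of $[0,T]$, and their limit continues the singular solution beyond $T_*$.
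\end{abstract}

\section{Introduction}\label{s_intro}

The velocity $u$ and the pressure $p$ of an ideal incompressible fluid in $\R^3$ satisfy
\begin{equation}\label{E}
 \partial_t u+(u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0,\qquad u(0)=u_0 .
\end{equation}
We write $\|\cdot\|_s$ for the norm of $H^s(\R^3)$ and $H^s_\sigma$ for the divergence-free vector fields of class $H^s$. The space $H^\infty_\sigma=\bigcap_sH^s_\sigma$ carries the topology given by all these norms. The local theory of \eqref{E} is classical.

\begin{Th}[Kato \cite{kato}; see also \cite{ebin_marsden,bkm}]\label{th_kato}
Let $s>5/2$. Every $u_0\in H^s_\sigma$ has a unique maximal solution $u\in C([0,\Life(u_0));H^s_\sigma)$. The lifespan $\Life(u_0)\in(0,\infty]$ is the same for all $s>5/2$ with $u_0\in H^s_\sigma$. For $T>0$ the set $U_T=\{\Life>T\}$ is open in $H^s_\sigma$, and $u_0\mapsto u$ is continuous from $U_T$ to $C([0,T];H^s_\sigma)$.
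\end{Th}

Inci \cite{inci} proved that the continuity of the solution map $E_T:u_0\mapsto u(T)$ cannot be improved: $E_T$ is nowhere locally uniformly continuous and nowhere differentiable. Smooth solutions are now known to blow up \cite{openai}, so there is a second question, about the domain of $E_T$. Theorem \ref{th_kato} says that $\Life$ is lower semicontinuous: a small change of the initial value cannot bring a singularity much forward. Can it postpone or remove one? Our main result says that it can.

\begin{Th}\label{th_unstable}
Let $0<T_*<T<\infty$. There are $u_0,u_0^j\in H^\infty_\sigma$ with $u_0^j\to u_0$ in $H^\infty_\sigma$ and
\[
 \Life(u_0)=T_*,\qquad \Life(u_0^j)>T\quad\text{for all } j .
\]
\end{Th}

As $U_T$ is open, every neighborhood of the singular datum $u_0$ contains an open set of data that are regular on $[0,T]$.

\begin{Coro}
The lifespan is not continuous on $H^\infty_\sigma$, nor on $H^s_\sigma$ for any $s>5/2$. The closure of $U_T$ contains smooth data with arbitrarily short lifespan.
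\end{Coro}

\begin{Th}\label{th_continuation}
The data in Theorem \ref{th_unstable} can be chosen so that the solutions $u^j$ converge in $C([0,T];L^2\cap C^\alpha)$ for every $\alpha<1$. The limit $u$ is a weak solution of \eqref{E} with constant energy, and on $[0,T_*)$ it is the classical solution with initial value $u_0$. Moreover $u$ has a particle trajectory $x(t)$ such that
\begin{itemize}
\item[(i)] all spatial derivatives of $u^j$ converge locally uniformly outside the curve $\{(t,x(t))\,|\,T_*\le t\le T\}$;
\item[(ii)] for every $t\in[T_*,T]$, $u(t)$ is not Lipschitz on any neighborhood of $x(t)$.
\end{itemize}
\end{Th}

Theorem \ref{th_unstable} is not a formal consequence of blow-up. The equation $\dot x=x^2$ has singular solutions and a continuous lifespan. For \eqref{E}, scaling gives $\Life(\lambda u_0)=\Life(u_0)/\lambda$, which again depends continuously on $\lambda>0$. We do not decide whether stable singularities exist as well, nor whether the solutions $u^j$ are global.

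\emph{Related work}: The regularity of $E_T$ was studied in \cite{ebin_marsden,himonas,inci}. Blow-up from $C^{1,\alpha}$ data is due to Elgindi \cite{elgindi}, and blow-up from smooth data in a domain with boundary to Chen and Hou \cite{chen_hou}. Stability results for such singularities hold within classes of symmetric solutions \cite{egm,chen_hou}. Smooth blow-up on $\R^3$ was obtained by OpenAI \cite{openai}, following the layer cascades of C\'ordoba and Mart\'inez-Zoroa \cite{cmz}. Alp\"oge, Buckmaster and Coiculescu \cite{abc} treated the torus, and Shao, Wei and Zhang \cite{swz} the axisymmetric case. Zheng's exposition \cite{zheng} of \cite{openai} notes that stability under perturbation of the datum is not established. We are not aware of an earlier example of an Euler singularity that is a limit of longer-lived smooth solutions. For the mass-critical Schr\"odinger equation, results of this type are due to Merle \cite{merle} and to Merle, Rapha\"el and Szeftel \cite{mrs}.

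Our singular solution is different from that of \cite{openai}, but much of the method comes from there. This includes the amplification of a localized wave by the shear of the preceding one, the reduced system \eqref{model}, the skewed profile which keeps the pressure Hessian bounded above, and the use of this bound, familiar from Brenier \cite{brenier}, to solve a linear two-point problem. The expansion in Section \ref{s_waves} follows \cite{openai,cheverry}. A cutoff in time and slowly increasing finite orders are also used in \cite{abc}, and a nonlinear endpoint problem is solved in Gevrey classes in \cite{swz}.

The main new ingredient is Section \ref{s_layers}. In \cite{openai} the time interval is shortened at each stage. We have to follow every wave on one fixed interval, long after it has served its purpose, and to keep the sign of its pressure. This is possible because the vorticity of a thin layer is a Jacobi field for a potential that hardly changes from one layer to the next. The same potential restores the geometry needed for the next amplification. We also give a short nonlinear correction argument in Sobolev spaces (Proposition \ref{prop_shadow}). As a result the proof uses no estimate from the papers above, apart from Theorem \ref{th_kato}.

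\section{Lagrangian description}\label{s_lagr}

In Sections \ref{s_lagr} and \ref{s_waves} we fix $0<T\le1$ and $I=[0,T]$. The parameter $\Lambda$ is at least $2$, so that constant factors can be absorbed in powers $\Lambda^C$. Exponents $C$ may depend on $T$ and on the orders of differentiation. We write $\PP$ for the Leray projection, $\PP^\perp=1-\PP$, $(du)_{ij}=\partial_ju_i$ and $(a\otimes b)z=(b\cdot z)a$.

Suppose that $u\in C^1(I;H^\infty_\sigma)$ satisfies
\begin{equation}\label{forced}
 \partial_tu+(u\cdot\nabla)u+\nabla p=f,\qquad \nabla p=\PP^\perp\big(f-(u\cdot\nabla)u\big)
\end{equation}
with $f\in C(I;H^\infty)$. If $f=0$ we call $u$ a \emph{smooth solution}. Let $\varphi(t,y)$ be the flow of $u$ with $\varphi(0)=\id$, and put
\[
 F=d\varphi,\qquad M=du\circ\varphi,\qquad Q=(\nabla^2p-df)\circ\varphi .
\]
Then $\det F=1$, $\dot F=MF$, $\ddot F=-QF$ and $\dot M+M^2=-Q$. We measure $u$ by
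\[
 [u]_m=\sup_t\|u(t)\|_m+\sup_{t,t'}\|F(t)F(t')^{-1}\|_{L^\infty}.
\]

\begin{Lemma}\label{lemma_poly}
For every $m$ there are $m',C$ such that the following holds if $[u]_{m'}$ and $\sup_t\|f\|_{m'}$ are at most $\Lambda$. The map $\varphi-\id$ is bounded by $\Lambda^C$ in $C^2(I;H^m)$, and composition with $\varphi(t)^{\pm1}$ has norm at most $\Lambda^C$ on $H^m$.
\end{Lemma}

\begin{proof}
For $|\alpha|\le1$ integrate $\dot\varphi=u\circ\varphi$ and $\dot F=MF$. For $|\alpha|\ge2$, the difference $\partial_t\partial^\alpha\varphi-M\partial^\alpha\varphi$ is a sum of products of a derivative of $u$, composed with $\varphi$, and of lower derivatives of $\varphi$. The propagator of $\partial_t-M$ is $F(t)F(t')^{-1}$. Duhamel's formula and induction thus bound $\partial^\alpha(\varphi-\id)$ in $L^2\cap L^\infty$. The rest follows from the chain rule, $\det F=1$ and $\ddot\varphi=(f-\nabla p)\circ\varphi$.
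\end{proof}

For our solutions the initial value problem is exponentially ill-conditioned. The two-point problem is not.

\begin{Lemma}\label{lemma_bvp}
Let the matrix fields $F,F^{-1}\in C^2(I;C^{m+1}_b)$ and $Q\in C(I;C_b^{m+1})$ have norms at most $\Lambda$, and assume $Q\eta\cdot\eta\le2T^{-2}|\eta|^2$ for all $\eta\in\R^3$. For $g\in C(I;H^m_\sigma)$ there is a unique $z\in C^2(I;H^m_\sigma)$ with
\[
 \PP F^\top\big(\partial_t^2(Fz)+QFz\big)=g,\qquad z(0)=z(T)=0,
\]
and $\|z\|_{C^2H^m}\le\Lambda^C\|g\|_{CH^m}$.
\end{Lemma}

\begin{proof}
On $H^1_0(I;L^2_\sigma)$ consider the form
\[
 \mathfrak b(z,z')=\int_I\langle\partial_t(Fz),\partial_t(Fz')\rangle-\langle QFz,Fz'\rangle\,dt .
\]
Poincar\'e's inequality in $t$ gives $\mathfrak b(z,z)\ge(1-2\pi^{-2})\|\partial_t(Fz)\|^2\ge\Lambda^{-C}\|z\|^2_{H^1L^2}$. The Lax--Milgram theorem provides a unique weak solution.

The translate $z(t,\cdot+x)$ solves the problem with translated $F,Q,g$. The corresponding form is a $C^m$ function of $x$ in operator norm, with derivatives bounded by $\Lambda^C$. Differentiating in $x$ gives $\|z\|_{H^1H^m}\le\Lambda^C\|g\|_{CH^m}$. By the same argument the coercive operator $\PP F^\top F$ on $L^2_\sigma$ has an inverse of norm at most $\Lambda^C$ on $H^m_\sigma$. Hence the equation can be solved for $\ddot z$. This gives first $z\in H^2(I;H^m)$, and then $z\in C^2(I;H^m)$ with the stated bound.
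\end{proof}

\begin{Prop}\label{prop_shadow}
For every integer $m\ge6$ there are integers $m_1>m$, $\kappa$ and $\kappa_l$, $l\ge0$, with the following property. Let $(\bar u,\bar p)$ satisfy \eqref{forced}, with flow $\bar\varphi$, and assume
\[
 [\bar u]_{m_1}\le\Lambda,\qquad \sup_t\|f\|_{m_1}\le\Lambda^{-\kappa},\qquad \nabla^2\bar p\le T^{-2}.
\]
Then there is a smooth solution $u$ on $I$ with $[u]_l\le\Lambda^{\kappa_l}$ for all $l$ and
\[
 \sup_t\big(\|u-\bar u\|_m+\|\nabla p-\nabla\bar p\|_m+\|\varphi-\bar\varphi\|_{L^\infty}\big)\le\Lambda^{-1}.
\]
\end{Prop}

\begin{proof}
Put $k=m+5$, $\rho=\Lambda^{-\kappa}$, $\bar Y=\bar\varphi-\id$ and $E=\{Y\in C^2(I;H^k)\,|\,Y(0)=0\}$. We take $m_1$ large enough for the uses of Lemma \ref{lemma_poly} below. The exponents $C$ will not depend on $\kappa$. Let $Y_T$ and $\Gamma$ be the mollifications of $\bar Y(T)$ and $\bar F(T)^{-1}$ at scale $\rho$. For $Y\in E$ and $\psi=\id+Y$ define
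\[
 \Phi(Y)=\Big(\PP(d\psi^\top\ddot Y),\ \ \PP^\perp\!\int_0^1\operatorname{adj}(1+r\,dY)\,Y\,dr,\ \ \PP\big(\Gamma(Y(T)-Y_T)\big)\Big).
\]
By the Piola identity, the divergence of the second component is $\det d\psi-1$. The curl of the first is $\sum_i\nabla\ddot Y_i\times\nabla\psi_i$. Both are of class $H^{k-1}$. So, as in \cite{ebin_marsden,inci_lagr}, no derivative is lost: $\Phi$ is a bounded polynomial map from $E$ to $C(I;H^k_\sigma)\times\PP^\perp E\times H^k_\sigma$. We have $\|\Phi(\bar Y)\|\le\rho\Lambda^C$, and $\|d^2\Phi\|\le\Lambda^C$ on the unit ball around $\bar Y$.

The field $d\eta^\top\ddot{\bar\varphi}+\ddot{\bar F}^\top\eta$ is a gradient. Therefore $d\Phi(\bar Y)$ differs by at most $\rho\Lambda^C$ from
\[
 \mathcal L\eta=\big(\PP\bar F^\top(\ddot\eta+\bar Q^\top\eta),\ \PP^\perp z,\ \PP z(T)\big),\qquad z=\bar F^{-1}\eta .
\]
To solve $\mathcal L\eta=(g_1,g_2,g_3)$, write $z=g_2+(t/T)g_3+z'$ and determine $z'$ by Lemma \ref{lemma_bvp}. Thus $\|\mathcal L^{-1}\|\le\Lambda^C$. For large $\kappa$ the map $Y\mapsto Y-\mathcal L^{-1}\Phi(Y)$ is a contraction of the ball of radius $\rho^{1/2}$ around $\bar Y$. Its fixed point satisfies $\Phi(Y)=0$ and $\|d\Phi(Y)^{-1}\|\le\Lambda^C$.

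The translate $Y(\cdot+x)$ depends continuously on $x$ and solves the same equation with $\Gamma$ and $Y_T$ translated. These parameters are smooth in $x$, with derivatives of order $l$ bounded by $\rho^{-l}\Lambda^C$. By the implicit function theorem $x\mapsto Y(\cdot+x)\in E$ is smooth. Differentiating the equation repeatedly bounds each $\|\partial^\alpha Y\|_E$ by a power of $\Lambda$ depending only on $\alpha$, $m$, $\kappa$ and $T$.

The map $\varphi=\id+Y$ is proper and has Jacobian $1$, so it is a diffeomorphism. As $d\varphi^\top\ddot\varphi$ is a gradient, $u=\dot\varphi\circ\varphi^{-1}$ is a smooth solution, and the bounds on $[u]_l$ follow. Finally
\[
 (u-\bar u)\circ\varphi=\partial_t(Y-\bar Y)+\bar u\circ\bar\varphi-\bar u\circ\varphi
\]
gives $\|u-\bar u\|_{m+1}\le\Lambda^C\rho^{1/2}$. Then \eqref{forced} gives the same bound for $\|\nabla p-\nabla\bar p\|_m$. It remains to take $\kappa$ large.
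\end{proof}

\section{Waves}\label{s_waves}

We call a $C^1$ curve $M(t)$ of trace-free matrices \emph{admissible} if $Q=-\dot M-M^2$ is symmetric. The velocity gradient of a smooth solution along a trajectory is admissible.

\begin{Def}
A \emph{wave} for $M$ is a pair of nonvanishing vectors $(\xi,v)(t)$ with $\xi\cdot v=0$ and
\begin{equation}\label{wave}
 \dot\xi=-M^\top\xi,\qquad \dot v=-Mv+2\nu\,(\nu\cdot Mv),\qquad \nu=\xi/|\xi| .
\end{equation}
\end{Def}

These are the equations of geometric optics for \eqref{E}, see \cite{craik,lifschitz}. They preserve $\xi\cdot v$. By direct computation, $(\xi,v)$ is also a wave for $M\pm v\otimes\xi$, and this curve is admissible, with $Q$ replaced by
\begin{equation}\label{Qplus}
 Q\mp2(\xi\cdot Mv)\,\nu\otimes\nu .
\end{equation}

Consider a wave on $[t_0,T]$ with $|\xi(t_0)|=1$, and a continuous nondecreasing function $g:[t_0,T]\to(0,1]$. We shall use two conditions.
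\begin{itemize}
\item[(W1)] $|v(t_0)|\le\Lambda g(t_0)$, and for $t'\le t$ the propagator of the second equation in \eqref{wave}, from $\xi(t')^\perp$ to $\xi(t)^\perp$, has norm at most $\Lambda g(t)/g(t')$.
\item[(W2)] $\xi\cdot Mv\ge0$ on $[t_0,T]$.
\end{itemize}

\begin{Prop}\label{prop_wave}
For every integer $m\ge6$ there are $m'\ge m$, $\gamma$ and $\gamma_l$, $l\ge0$, with the following property. Let $0<\eps\le\Lambda^{-\gamma}$, and let $u$ be a smooth solution on $I$ with $[u]_{m'}\le\Lambda$ and $\nabla^2p\le k_0\le T^{-2}-\Lambda^{-1}$. Let $(\xi,v)$ be a wave for $M(t,0)$ on $[t_0,T]$ satisfying (W1) and (W2). Assume one of the following:
\[
 \text{(a)}\ \ t_0+\Lambda^{-1}\le T\ \text{ and }\ g(t_0+\Lambda^{-1})\le\eps^\gamma;\qquad\qquad\text{(b)}\ \ t_0=0 .
\]
Then there is a smooth solution $u^+$ on $I$ such that:
\begin{itemize}
\item[(i)] $[u^+]_l\le\eps^{-\gamma_l}$ for all $l$, and $\nabla^2p^+\le k_0+\Lambda^{-1}$.
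\item[(ii)] At the label $y=0$ we have $|\varphi^+-\varphi|\le\eps^{1/2}$ on $I$, and on $[t_0,T]$
\[
 |M^+-M-v\otimes\xi|+|Q^+-Q+2(\xi\cdot Mv)\nu\otimes\nu|\le\eps^{1/2}.
\]
\item[(iii)] $u^+-u=w'+w''$, where $\sup_t\|w'\|_m\le\eps$, $|w''|\le\eps^{1-1/m}$ and $|dw''|\le\eps^{-1/m}$. The field $w''$ is supported in $|x-\varphi(t,0)|\le\Lambda^{-1}$, and in case (a) it vanishes for $t\le t_0$.
\end{itemize}
\end{Prop}

\begin{proof}
Take $m_1,\kappa$ from Proposition \ref{prop_shadow} and put $N=m_1+3\kappa(m_1+2)$. The construction below has $N$ steps, each losing finitely many derivatives. We choose $m'$ so that Lemma \ref{lemma_poly} bounds all coefficients that occur by $\Lambda^C$. We choose $\gamma$ last, so $\eps\Lambda^C$ is as small as we please.

\emph{The principal term.} Extend $\xi$ by $\xi(t,y)=F^{-\top}\xi_0$, where $\xi_0=F(t_0,0)^\top\xi(t_0)$. Let $U_y(t,t')$ be the propagator on $\R^3$ of the second equation in \eqref{wave} at the label $y$. If $\tilde v$ solves that equation, then $c=\xi\cdot\tilde v$ is constant, and $\tilde v-c\,\xi/|\xi|^2\in\xi^\perp$ solves it with a source bounded by $\Lambda^C|c|$. Since $g$ is nondecreasing, (W1) gives $|U_0(t,t')|\le\Lambda^Cg(t)/g(t')$. By Duhamel's formula and Gronwall's lemma, applied after division by $g(t)/g(t')$,
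\begin{equation}\label{propagator}
 |\partial_y^\alpha U_y(t,t')|\le\Lambda^Cg(t)/g(t')\qquad(t_0\le t'\le t,\ \ |y|\le r),
\end{equation}
provided $r$ is a sufficiently negative power of $\Lambda$. The exponent $C$ here does not depend on $r$. Let $v(t,y)$ be the solution whose value at $t_0$ is the orthogonal projection of $v(t_0)$ to $\xi(t_0,y)^\perp$. By (W2), $-\Lambda^Cr\le\xi\cdot Mv\le\Lambda^C$ for $|y|\le r$.

Choose a $2\pi$-periodic function $\phi$ of mean zero with $\phi'(0)=1$, $-r\le\phi'\le1$ and $\|\phi\|_{C^l}\le C_lr^{-l}$. For $\phi'$ one can take a bump of width $r$ minus its mean, normalized at $0$. Now fix $r=\Lambda^{-C}\le\Lambda^{-2}$ so small that
\begin{equation}\label{onesided}
 -2\phi'(\theta)\,\xi\cdot Mv\le\tfrac12\Lambda^{-1}\qquad(|y|\le r).
\end{equation}
In case (a) let $0\le\chi(t)\le1$ be smooth, equal to $0$ for $t\le t_0+\frac12\Lambda^{-1}$ and to $1$ for $t\ge t_0+\Lambda^{-1}$, with $|\dot\chi|\le C\Lambda$. In case (b) let $\chi=1$. Let $0\le\psi\le1$ be a bump supported in the unit ball, with $\psi(0)=1$. Set
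\[
 A_1=\chi(t)\,\psi(y/r)\,\phi(\theta)\,v(t,y),\qquad \partial_\theta\pi_1=-2\,\xi\cdot MA_1/|\xi|^2 .
\]
All primitives in $\theta$ are taken with mean zero.

\emph{The corrections.} We look for increments of the velocity and the pressure whose values at $\varphi(t,y)$ are $W$ and $\pi$, evaluated at $(t,y,\xi_0\cdot y/\eps)$. With $\mathcal D=F^{-\top}\nabla_y$, the spatial gradient becomes $\nabla^\eps=\mathcal D+\eps^{-1}\xi\partial_\theta$, whose components commute. The force needed in \eqref{forced} is
\[
 \mathcal R=(\partial_t+M)W+(W\cdot\nabla^\eps)W+\nabla^\eps\pi .
\]
For a profile $A\perp\xi$ of mean zero in $\theta$, put
\[
 \Psi_{ij}=|\xi|^{-2}\partial_\theta^{-1}(A_i\xi_j-\xi_iA_j),\qquad (\mathcal CA)_i=\sum_j\mathcal D_j\Psi_{ij}.
\]
Then $A+\eps\mathcal CA$ has the components $\eps\sum_j\nabla_j^\eps\Psi_{ij}$, so it is divergence free. We take
\[
 W=\sum_{k=1}^N\eps^k(A_k+\eps\mathcal CA_k+B_k),\qquad \pi=\sum_{k=1}^N(\eps^{k+1}\pi_k+\eps^k\bar\pi_k).
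\]
Here $A_k\perp\xi$ and $\pi_k$ have mean zero, $B_k$ and $\bar\pi_k$ do not depend on $\theta$, $\dv_y(F^{-1}B_k)=0$, and $B_1=0$, $\bar\pi_1=0$.

The coefficient of $\eps$ in $\mathcal R$ is $\dot\chi\psi\phi v$, which is bounded by $\Lambda^C\eps^\gamma$ together with its derivatives. Write $W_k=A_k+B_k+\mathcal CA_{k-1}$. For $2\le k\le N$ the coefficient of $\eps^k$ is
\[
 (\partial_t+M)(A_k+B_k)+(\xi\cdot B_k)\partial_\theta A_1+\mathcal D\bar\pi_k+\xi\partial_\theta\pi_k-S_k,
\]
where $S_k$ contains only terms of lower index:
\begin{multline*}
 -S_k=(\partial_t+M)\mathcal CA_{k-1}+\mathcal D\pi_{k-1}+(\xi\cdot\mathcal CA_{k-1})\partial_\theta A_1\\
 +\sum_{i+j=k}(W_i\cdot\mathcal D)W_j+\sum_{i+j=k+1,\ i,j\ge2}(\xi\cdot W_i)\partial_\theta W_j .
\end{multline*}
Denote the mean in $\theta$ by $\langle\cdot\rangle$. Let $z$ be given by Lemma \ref{lemma_bvp} with right-hand side $\PP F^\top\langle S_k\rangle$, and put $B_k=F\dot z$. Since $(\partial_t+M)F\dot z=\partial_t^2(Fz)+QFz$, we obtain $(\partial_t+M)B_k+\mathcal D\bar\pi_k=\langle S_k\rangle$ for some $\bar\pi_k$. Next put $\tilde S_k=S_k-\langle S_k\rangle-(\xi\cdot B_k)\partial_\theta A_1$ and
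\[
 A_k(t)=\int_{t_0}^tU_y(t,t')(1-\nu\otimes\nu)\tilde S_k(t')\,dt',\qquad
 \partial_\theta\pi_k=\frac{\xi\cdot\tilde S_k-2\,\xi\cdot MA_k}{|\xi|^2}.
\]
Then the coefficient of $\eps^k$ vanishes.

Every term of $\tilde S_k$ contains one of the profiles $A_i,\pi_i$ with $i<k$. By \eqref{propagator} and induction, $A_k$, $\partial_tA_k$ and $\pi_k$ are supported in $|y|\le r$ and are bounded by $\Lambda^Cg(t)$, together with their derivatives in $(y,\theta)$. In case (a) they vanish for $t$ near $t_0$, and we extend them by zero. By Lemma \ref{lemma_bvp}, $B_k$, $\partial_tB_k$ and $\mathcal D\bar\pi_k$ are bounded by $\Lambda^C$ in $C(I;H^l)$ for the orders $l$ that are needed.

Restriction to $\theta=\xi_0\cdot y/\eps$ costs a factor $\eps^{-l}\Lambda^C$ in $H^l$. Adding the increments to $u$ and $p$ therefore gives a solution $(\bar u,\bar p)$ of \eqref{forced} with
\[
 \|\bar u\|_{m_1}\le\eps^{-m_1},\qquad \|f\|_{m_1}\le\eps^{-m_1}\Lambda^C(\eps^{N+1}+\eps^\gamma)\le\eps^{N-m_1}.
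\]
At the point $\varphi(t,y)$, and up to errors bounded by $\eps\Lambda^C$,
\begin{equation}\label{leading}
 d\bar u=M+\chi\psi\phi'\,v\otimes\xi,\qquad \nabla^2\bar p=Q-2\chi\psi\phi'\,(\xi\cdot Mv)\,\nu\otimes\nu .
\end{equation}
By \eqref{onesided}, $\nabla^2\bar p\le k_0+\frac34\Lambda^{-1}$.

\emph{The flow of $\bar u$.} A curve $\varphi(t,y(t))$ is a trajectory of $\bar u$ exactly when $y(t)$ and $\theta(t)=\xi_0\cdot y(t)/\eps$ satisfy
\[
 \dot y=F^{-1}W,\qquad \dot\theta=\eps^{-1}\xi\cdot W .
\]
Because $\xi\cdot A_1=0$, this vector field has $C^1$ norm at most $\eps\Lambda^C$ in the independent variables $(y,\theta)$. Its flow thus moves points by at most $\eps\Lambda^C$ and has bounded derivative. It follows that $[\bar u]_{m_1}\le\eps^{-m_1-2}$. It also follows that the particle with label $0$ stays within $\eps\Lambda^C$ of $(y,\theta)=(0,0)$, where $\psi=\phi'=1$.

\emph{The exact solution.} Apply Proposition \ref{prop_shadow} to $\bar u$, with $\eps^{-3(m_1+2)}$ in place of $\Lambda$. The resulting solution $u^+$ satisfies (i). The quantities $d^2\bar u$ and $\nabla^3\bar p$ are bounded by $C\eps^{-2(m_1+2)}$. Hence replacing $(\bar u,\bar p,\bar\varphi)$ by $(u^+,p^+,\varphi^+)$ changes the velocity gradient and the pressure Hessian along the particle by at most $\eps$. So (ii) follows from \eqref{leading}, since $(1-\chi)|v|\le\Lambda^C\eps^\gamma$. For (iii), let $w''$ be the part of $\bar u-u$ that comes from the terms $A_k+\eps\mathcal CA_k$.
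\end{proof}

\section{Vortex layers}\label{s_layers}

This section is about ordinary differential equations. Let $(\xi,v)$ be a wave for an admissible curve $M$. We think of $\nu^\perp$ as the tangent plane of a thin layer of vorticity $\xi\times v$. Put
\[
 \Pi=1-\nu\otimes\nu,\qquad A=\Pi M\Pi,\qquad K=\Pi Q\Pi-\dot\nu\otimes\dot\nu .
\]
For tangent fields put $D=\Pi\partial_t$, $Jz=\nu\times z$ and $z\wedge z'=Jz\cdot z'$. A \emph{Jacobi field} is a tangent field with $D^2\eta=-K\eta$. Note that $K$ is symmetric.

\begin{Lemma}\label{lemma_jacobi}
We have
\begin{equation}\label{tangential}
 \partial_t|\xi|=|\xi|\tr A,\qquad \dot\nu=-\Pi M^\top\nu,\qquad Dv=-Av,\qquad DA+A^2=-K .
\end{equation}
All solutions of $De=Ae$, of $D\eta=A\eta+cv$ with constant $c$, and of $D\varpi=A^\top\varpi$ are Jacobi fields. The vorticity $\xi\times v$ solves the last equation.
\end{Lemma}

\begin{proof}
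The first three identities follow from \eqref{wave} and $\tr M=0$. A solution of $\dot e=Me$ that is tangent at one time stays tangent, and satisfies $De=Ae$ and $\ddot e=-Qe$. Since $\Pi\ddot e=D^2e-(\dot\nu\cdot e)\dot\nu$, we get $D^2e=-Ke$, which is the fourth identity. It also holds for $A^\top$. The remaining claims follow by differentiation and from the identity
\begin{equation}\label{adjugate}
 J(\tr A-A)=A^\top J,
\end{equation}
valid for every endomorphism of a plane.
\end{proof}

The last statement is a tangential version of Ohkitani's equation $\ddot\omega=-Q\omega$ for the vorticity \cite{ohkitani}.

Fix a symmetric matrix $K_*$ with $(K_*)_{23}=-1$. In this section the constants $C$, and those in $O(\cdot)$ and $\asymp$, depend only on $K_*$. We fix a small $\delta>0$, depending only on $K_*$, and assume $0\le t_0<T\le\delta$. For a large parameter $L$ put
\[
 h=e^L,\qquad G=e^{L^{2/3}} .
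\]
Every power of $L$ is eventually smaller than $G$, and $G^C=h^{o(1)}$ as $L\to\infty$.

\begin{Def}\label{def_layer}
An admissible curve $M$ \emph{carries a layer of level $L$ from time $t_0$} if it has a wave $(\xi,v)$ on $[t_0,T]$ with the following properties, where $B=M-v\otimes\xi$, $q=v/|v|$ and $n=\nu\times q$.
\begin{itemize}
\item[(L1)] $|\xi(t_0)|=1$ and $|v(t_0)|=h$. On $[t_0,T]$ we have $|\xi|\ge1/G$, $|\xi||v|\ge h/G$ and $|B|+|\dot B|\le G$.
\item[(L2)] $|q(t_0)-e_2|+\sup_{[t_0,T]}\big(|\nu-e_1|+|\dot\nu+e_2|+|K-K_*|\big)\le\delta-1/L$.
\item[(L3)] The number $b=(n\cdot Mq)(t_0)$ lies in $[L^{-10},L^{-8}]$.
\end{itemize}
The layer is \emph{strict} if this holds with $\sqrt G$ in place of $G$, with $\delta-2/L$ in (L2), and with $[2L^{-10},\frac12L^{-8}]$ in (L3).
\end{Def}

For a layer $|A|\le G$. The fundamental matrices of $De=Ae$ and $D\varpi=A^\top\varpi$, normalized at $t_0$, consist of Jacobi fields. So they are bounded by $CG$. Their determinant is $|\xi|\ge1/G$. Hence they and their inverses are bounded by $G^C$, and
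\begin{equation}\label{layer_bounds}
 |\xi|\le G^C,\qquad |\xi||v|\le CGh .
\end{equation}

\begin{Lemma}\label{lemma_open}
There is $C_0$ such that the following holds for large $L$. If $M$ carries a strict layer of level $L$ from $t_0$, then every admissible $\tilde M$ with $|\tilde M-M|+|\tilde Q-Q|\le h^{-C_0}$ on $[t_0,T]$ carries a layer of level $L$ from $t_0$.
\end{Lemma}

\begin{proof}
The equation $\dot e=Me$ and the second equation in \eqref{wave} preserve the scalar product with $\xi$. On $\xi^\perp$ their propagators are bounded by $G^C$ in both time directions, as we have just seen. By Duhamel's formula the propagators on $\R^3$, and thus also that of $\dot\xi=-M^\top\xi$, are bounded by $h^C$. So the wave for $\tilde M$ with the same values at $t_0$ differs from $(\xi,v)$ by at most $h^{C-C_0}$. By \eqref{Qplus} and \eqref{tangential}, the quantities in (L1)--(L3) are smooth functions of $(M,Q,\xi,v)$, with derivatives bounded by $h^C$. They therefore change by at most $h^{C-C_0}$.
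\end{proof}

\begin{Prop}\label{prop_layer}
Let $L$ be large, let $M$ carry a layer of level $L$ from $t_0$, and assume $t_1=t_0+L^{-18}<T$. Put $\Lambda=e^{2L^2}$. Then there are a wave $(\xi^+,v^+)$ for $M$ on $[t_0,T]$ and a function $g$ which satisfy (W1), (W2) and $g(t_0+\Lambda^{-1})\le e^{-L^4/2}$, such that $M+v^+\otimes\xi^+$ carries a strict layer of level $L^2$ from $t_1$.
\end{Prop}

\begin{proof}
Put $s=t-t_0$. Let $(\xi^+,v^+)$ be the wave with $\xi^+(t_0)=n$ and $v^+(t_0)=q$. We multiply $v^+$ by a constant only at the end.

\emph{Step 1: the wave vector.} Let $f_1,f_2$ be the tangent frame with $Df_i=0$ which equals $q,n$ at $t_0$. By (L2) it is within $O(\delta)$ of $e_2,e_3$. In this frame $K_{12}=-1+O(\delta)$. Define $e$ and $\eta$ by
\[
 De=Ae,\quad e(t_0)=f_1,\qquad\qquad D\eta=A\eta+v/h,\quad\eta(t_0)=0 .
\]
These are Jacobi fields with $D\eta(t_0)=f_1$ and $De(t_0)=A_{11}(t_0)f_1+bf_2$. Integrating the Jacobi equation twice gives, in the frame $f_1,f_2$,
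\begin{align*}
 \eta&=\big(s+O(s^3),\ \tfrac16s^3+O(\delta s^3)\big),\\
 e-A_{11}(t_0)\eta&=\big(1+O(s^2),\ bs+\tfrac12s^2+O(\delta s^2)\big).
\end{align*}
Hence
\begin{equation}\label{lambda}
 \lambda:=\eta\wedge e=bs^2+\tfrac13s^3+O(\delta s^3),\qquad \lambda\asymp bs^2+s^3,\qquad\lambda\ge s^2/G .
\end{equation}
The two leading terms have the same sign. This is why we asked for $(K_*)_{23}<0$.

Write $\xi^+=P\nu+\zeta$ with $\zeta$ tangent. By \eqref{wave} and \eqref{tangential},
\[
 D\zeta=-A^\top\zeta,\qquad \partial_t(P/|\xi|)=-\zeta\cdot v+|\xi|^{-1}\zeta\cdot(\dot\nu-B\nu).
\]
By \eqref{adjugate}, $\zeta=Je/|\xi|$. Thus $|\zeta|+|D\zeta|\le G^C$ and $\zeta\cdot\eta=-\lambda/|\xi|$. Since $\partial_t(\zeta\cdot\eta)=\zeta\cdot v/h$, we conclude that
\begin{equation}\label{P}
 P=h\lambda+O(G^Cs),\qquad |\dot P|\le G^Ch .
\end{equation}

\emph{Step 2: amplification.} Let $a=(\nu\cdot Mq)(t_0)=-(\dot\nu\cdot q)(t_0)$, which lies in $[\frac12,2]$ by (L2). Put
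\[
 \beta=b/a,\qquad\mu=\sqrt{a/h},\qquad\tau=\sqrt{ah}\,s .
\]
In this step $\tau\le\tau_1:=h^\vartheta$, where $0<\vartheta\le1/10$ is a small constant chosen below. Primes denote derivatives in $\tau$.

Let $R$ be the matrix with columns $\nu,q,n$, and put $\mathsf M=R^\top MR$ and $\Gamma=R^\top\dot R$. Then $\mathsf M=|\xi||v|\,e_2\otimes e_1+R^\top BR$ and $|\Gamma|\le CG$. By \eqref{tangential}, $\Gamma e_2=(\mathsf M_{12},0,-\mathsf M_{32})$. By (L1), the quantities $R^\top BR$ and $|\xi||v|/h$ change by $O(G^Cs)$. Let $\Sigma=\operatorname{diag}(1,\mu,1)$, and write $N^\sharp=(ah)^{-1/2}\Sigma N\Sigma^{-1}$ for a matrix $N$. We obtain
\begin{align*}
 \mathsf M^\sharp&=e_2\otimes e_1+(e_1+\beta e_3)\otimes e_2+O(h^{-1/3}),\\
 \Gamma^\sharp&=(e_1-\beta e_3)\otimes e_2+O(h^{-1/3}).
\end{align*}
In the variables $R^\top\xi^+=\Sigma X$ and $R^\top v^+=\mu\Sigma^{-1}V$, equation \eqref{wave} reads
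\[
 X'=-(\mathsf M^\sharp-\Gamma^\sharp)^\top X,\qquad
 V'=-(\mathsf M^\sharp+\Gamma^\sharp)V+2\Sigma^2X\,\frac{X\cdot\mathsf M^\sharp V}{|\Sigma X|^2},
\]
with $X(0)=e_3$ and $V(0)=e_2$. Moreover $\xi^+\cdot Mv^+=a\,X\cdot\mathsf M^\sharp V$.

The leading matrix in the equation for $X$ is nilpotent. So
\[
 X=(Z,-Z',1)+O(h^{C\vartheta-1/3}),\qquad Z=\beta\tau^2 .
\]
Put $\Delta=1+Z^2$. Up to errors $O(h^{C\vartheta-1/3})$ in the coefficients, the equation for $V$ is
\begin{equation}\label{model}
 \begin{gathered}
 V_1'=-2V_2+2Z\Xi/\Delta,\qquad V_2'=-V_1,\qquad V_3'=2\Xi/\Delta,\\
 \Xi=-Z'V_1+(Z+\beta)V_2 .
 \end{gathered}
\end{equation}
For solutions of \eqref{model} we have $(\Delta V_2')'=2(1-\beta Z)V_2$. Equivalently, $W=\sqrt\Delta\,V_2$ satisfies
\begin{equation}\label{schroedinger}
 W''=\mathcal VW,\qquad \mathcal V=2/\Delta+Z'^2/\Delta^2 .
\end{equation}
Since $Z'^2=4\beta Z$, we have $0<\mathcal V\le\min(4,C/Z^2)$, and $\mathcal V\ge1$ for $\tau\le\beta^{-1/2}$.

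From now on $W$ is the solution with $W(0)=1$ and $W'(0)=0$. Then
\begin{equation}\label{growth}
 0\le W'\le2W,\qquad W(1)\le e^2,\qquad W(\tau_1)\ge\cosh\beta^{-1/2}.
\end{equation}
The ratio $r=W/W'$ satisfies $r'=1-\mathcal Vr^2$ and $r(1)\le2$. Hence $r\le\tau+1$ for $\tau\ge1$. On $[\tau_1/2,\tau_1]$ this gives $\mathcal Vr^2\le C(\beta\tau)^{-2}\le1/2$. Therefore
\begin{equation}\label{ratio}
 \tau_1/4\le W(\tau_1)/W'(\tau_1)\le2\tau_1 .
\end{equation}

Every solution of \eqref{schroedinger} has the form $W\psi$ with $W^2\psi'$ constant. As $W$ is increasing, the propagator of \eqref{model} from $\tau'$ to $\tau\ge\tau'$ is bounded by $h^{C\vartheta}W(\tau)/W(\tau')$. The exponents $C$ do not depend on $\vartheta$. If $\vartheta$ is small, Duhamel's formula gives the same bound for the true equation, and with $y=W/\sqrt\Delta$ it gives
\begin{equation}\label{V}
 \begin{aligned}
 V&=\big(-y',\ y,\ (Zy)'\big)+O(h^{-1/4}y),\\
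 \xi^+\cdot Mv^+&=a\big(Z'y'+(Z+\beta)y\big)+O(h^{-1/4}y).
 \end{aligned}
\end{equation}
The third component of $V$ is obtained from $X\cdot V=0$. Since $W'\ge0$, we have $Z'y'\ge-4\beta Z^2y/\Delta\ge-Zy$. So $\xi^+\cdot Mv^+\ge\frac12a\beta y>0$ for $\tau\le\tau_1$.

\emph{Step 3: the rest of the interval.} Now let $s\ge s_1:=\tau_1/\sqrt{ah}$, so that $hs^2\ge h^{2\vartheta}/2$. By \eqref{lambda} and \eqref{P},
\[
 P\asymp h\lambda\ge hs^2/G,\qquad |h/P-1/\lambda|\le G^C/(hs^3).
\]
Put $\mathsf v=\Pi v^+$. Then $\nu\cdot v^+=-\zeta\cdot\mathsf v/P$, and \eqref{wave} gives
\[
 D\mathsf v=-A\mathsf v-(\nu\cdot v^+)(\Pi M\nu+\dot\nu)+2\zeta\,\frac{\xi^+\cdot Mv^+}{|\xi^+|^2}.
\]
Let $w_2=|\xi|v/h$, so that $\Pi M\nu=hw_2+O(G)$. We have $|w_2|+|Dw_2|\le CG$. Also $|\zeta\cdot w_2|\le G^Cs$, because this product vanishes at $s=0$. For tangent vectors put $|z|_s=|z|+|\zeta\cdot z|/s$. Expanding $\xi^+\cdot Mv^+$ into normal and tangential parts, we find
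\begin{gather}
 \xi^+\cdot Mv^+=-P\,\dot\nu\cdot\mathsf v+O(G^C)|\mathsf v|_s,\label{sign}\\
 D\mathsf v=-A_\infty\mathsf v+O\Big(\frac{G^C}{hs^2}\Big)|\mathsf v|_s,\qquad A_\infty=A-\frac{w_2\otimes\zeta}{\lambda}.\label{limit}
\end{gather}

The limiting equation can be solved in terms of Jacobi fields. From $\zeta\cdot e=0$ and $\zeta\cdot\eta=-\lambda/|\xi|$ we get $De=A_\infty e$ and $D\eta=A_\infty\eta$. In particular $\tr A_\infty=\dot\lambda/\lambda$. So $w=\lambda\mathsf v$ satisfies
\begin{equation}\label{w}
 Dw=(\tr A_\infty-A_\infty)w+O\Big(\frac{G^C}{hs^2}\Big)|w|_s .
\end{equation}
By \eqref{adjugate}, $w$ solves the equation without the error term if and only if $D(Jw)=A_\infty^\top Jw$. One solution is $w_2$, by Lemma \ref{lemma_jacobi} and $w_2\cdot Jw_2=0$. For a second one, let $\varpi$ be the Jacobi field with $\varpi(t_0)=0$ and $D\varpi(t_0)=f_2$. For $z=e$ and $z=\eta$, the quantity $\varpi\cdot Dz-D\varpi\cdot z$ is constant and vanishes at $t_0$. Hence $D\varpi=A_\infty^\top\varpi$, and
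\[
 w_1=-J\varpi=sf_1+O(s^3)
\]
is a solution. The Wronskian $w_2\wedge w_1$ is a constant multiple of $\lambda$. Both are $bs^2+O(s^3)$ as $s\to0$ with $L$ fixed, so they are equal.

Write a solution of \eqref{w} as $w=c_1w_1+c_2w_2$, and put $\mathcal N=|c_1|+|c_2|/s$. Then $|w|_s\le G^Cs\mathcal N$. Variation of constants and $\lambda\ge s^2/G$ give
\begin{equation}\label{constants}
 |\dot c_1|+\frac{|\dot c_2|}{s}\le\frac{G^C}{hs^3}\,\mathcal N,\qquad \int_{s_1}^\infty\frac{G^C}{hs^3}\,ds\le h^{-\vartheta}.
\end{equation}
Thus $\mathcal N$ at most doubles. This holds for every solution $v^+\perp\xi^+$ and from every starting time, so the propagator is bounded by $h^C$ on $s\ge s_1$.

Let $c,c'$ be the values of $c_1,c_2$ at $s_1$ for our wave. At that time $\mathsf v=V_2q+\mu V_3n$. Up to factors $1+o(1)$ we have $w_2=q$, $\lambda=Z/h$, $ZV_2=W$ and $V_3=W'$, by \eqref{ratio} and \eqref{V}. Hence
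\[
 cs_1=s_1\,w_2\wedge\mathsf v=(1+o(1))\,\tau_1W'/h,\qquad w\cdot q=(1+o(1))\,W/h .
\]
By \eqref{ratio} it follows that $c>0$ and $\frac15cs_1\le cs_1+c'\le3cs_1$. Now \eqref{constants} gives, for all $s\ge s_1$,
\begin{equation}\label{w_final}
 w=cw_1+c'w_2+O(h^{-\vartheta/2}cs)=(cs+c')f_1+O(\delta cs),\qquad cs+c'\ge\tfrac15cs .
\end{equation}
So $|w|\asymp cs$, the direction of $w$ is $e_2+O(\delta)$, and $|w|_s\le G^C|w|$. By \eqref{sign} and (L2),
\[
 \xi^+\cdot Mv^+\ge(P/2-G^C)|\mathsf v|>0 .
\]
Together with Step 2 this proves (W2).

\emph{Step 4: the new layer.} Let $s\ge\sigma:=L^{-18}$, that is $t\ge t_1$. Then $P\ge h/G^C$. By \eqref{P}, the vectors $\nu^+=\xi^+/|\xi^+|$ and $\dot\nu^+$ differ from $\nu$ and $\dot\nu$ by $O(G^C/h)$. By \eqref{Qplus} and \eqref{layer_bounds}, $Q=O(G^C)+O(G^Ch)\,\nu\otimes\nu$. Passing from $M$ to $M+v^+\otimes\xi^+$ changes $Q$ only by a multiple of $\nu^+\otimes\nu^+$. Hence the potential of the new layer is
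\[
 K^+=K+O(G^C/h).
\]
By \eqref{w} and \eqref{w_final}, $w/c$ and $Dw/c$ differ from $w_1$ and $Dw_1$ by $O(h^{-\vartheta/3})$. In particular $q^+(t_1)=q(t_0)+O(\sigma)$. So the left-hand side of (L2) increases by $O(\sigma)$, and stays below $\delta-2/L^2$.

By \eqref{tangential}, $n^+\cdot Mq^+=-n^+\cdot\dot q^+$. The component $\nu\cdot v^+$ and its derivative are $O(G^C/h)|\mathsf v|$. Therefore
\[
 n^+\cdot Mq^+=-\frac{w\wedge Dw}{|w|^2}+O(G^C/h)=-\frac{\varpi\wedge D\varpi}{|\varpi|^2}+O(h^{-\vartheta/4}).
\]
Since $\varpi=sf_2+O(s^3)$, we have $\partial_t(\varpi\wedge D\varpi)=-\varpi\wedge K\varpi=-s^2+O(\delta s^2)$. At $t_1$ this gives
\[
 b^+=\tfrac13\sigma+O(\delta\sigma)\in[2L^{-20},\tfrac12L^{-16}] .
\]

Next, $|\xi^+|\asymp h\lambda$ and $|\xi^+||v^+|\asymp hcs$. Both are at least $C^{-1}$ times their values at $t_1$. Moreover $|M|+|\dot M|\le h^3\le e^{L^{4/3}/2}$. Multiply $v^+$ by the constant that makes $|\xi^+||v^+|=e^{L^2}$ at $t_1$. Then the wave $(\xi^+/|\xi^+(t_1)|,\,|\xi^+(t_1)|v^+)$ shows that $M+v^+\otimes\xi^+$ carries a strict layer of level $L^2$ from $t_1$.

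Finally let $g=W(\tau)/W(\tau_1)$ for $s\le s_1$, and $g=1$ for $s\ge s_1$. By Steps 2 and 3 the propagator is bounded by $h^Cg(t)/g(t')$. Since $hc\sigma\ge h^{-C}W(\tau_1)$, the normalized wave satisfies $|v^+(t_0)|\le h^Ce^{L^2}g(t_0)$. This proves (W1). The time $t_0+\Lambda^{-1}$ corresponds to $\tau\le1$, and $\beta\le2L^{-8}$. So \eqref{growth} gives $g(t_0+\Lambda^{-1})\le e^{-L^4/2}$.
\end{proof}

\section{Proof of Theorem \ref{th_unstable} and Theorem \ref{th_continuation}}\label{s_proofs}

If $u$ solves \eqref{E}, so does $\lambda u(\lambda t,x)$. It therefore suffices to prove both theorems for one value of $T$ and arbitrarily small values of $T_*$. We first construct the solution from which the iteration starts.

\begin{Lemma}\label{lemma_start}
There are $K_*$ and $0<T\le\delta$ such that for every $l$ and all sufficiently large $L$ there is a smooth solution $u$ on $[0,T]$ with
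\[
 [u]_l\le e^{L^2},\qquad\nabla^2p\le T^{-2}-1/L,
\]
for which $M(t,0)$ carries a layer of level $L$ from time $0$.
\end{Lemma}

\begin{proof}
For a trace-free matrix $N$ and a cutoff $\chi$ equal to $1$ near $0$, the field $\frac13\operatorname{curl}(\chi\,(Nx)\times x)$ has gradient $N$ at the origin. Choose in this way fields $a_1$ and $a_2$ with gradients $e_1\otimes e_2$ and $e_3\otimes e_2$.

Let $\psi\ne0$ be a radial bump. The pressure of $\nabla\psi\times e_1$ is a nonzero multiple of $\partial_1^2|x|^{-1}$ up to $O(|x|^{-4})$, and this expansion can be differentiated. So its derivative $\partial_2\partial_3$ takes both signs at arbitrarily distant points. Pressures add when supports are disjoint. Hence there is a multiple $a_3$ of a distant translate of this field such that the pressure of $a_1+a_3$ satisfies $\partial_2\partial_3p(0)=-1$.

Consider the solution with initial value $a_1+a_3+ba_2$, and along the particle $y=0$ the wave with $\xi(0)=e_1$, $v(0)=he_2$. Then $\dot\nu(0)=-e_2$ and $(n\cdot Mq)(0)=b$. Let $K_*$ be the value of $K(0)$ for $b=0$. Then $(K_*)_{23}=-1$, and $K_*$ determines $\delta$. By Theorem \ref{th_kato} we can fix $T\le\delta$ so that the following holds for all small $b$. The solution exists on $[0,T]$, with bounds independent of $b$. It satisfies $\nabla^2p\le T^{-2}-1$. The left-hand side of (L2) is at most $\delta/2$, and the propagators of \eqref{wave} are bounded by $2$.

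Take $b=L^{-9}$. Then $M+v\otimes\xi$ carries a strict layer of level $L$. Condition (W1) holds with $\Lambda=h$ and $g=1$, and (W2) holds because $\nu\cdot Mv=-\dot\nu\cdot v>0$. Apply case (b) of Proposition \ref{prop_wave} with $m=6$ and $\eps=h^{-\max(\gamma,2C_0)}$, and then Lemma \ref{lemma_open}. The resulting solution has $[u]_l\le e^{C_lL}\le e^{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_unstable} and Theorem \ref{th_continuation}]
Fix $T$ as in Lemma \ref{lemma_start}. Denote the constants of Proposition \ref{prop_wave} by $m'(m)$, $\gamma(m)$ and $\gamma_l(m)$. We may assume that $m'(m)$ is increasing. Put
\[
 \ell(m)=\max\big(2\gamma(m),\ \gamma_{m'(m+1)}(m)\big).
\]
For a large number $L_0\ge\ell(6)$ define
\[
 L_{j+1}=L_j^2,\qquad \Lambda_j=e^{2L_j^2},\qquad\eps_j=e^{-L_j^3},\qquad t_0=0,\qquad t_{j+1}=t_j+L_j^{-18}.
\]
The times $t_j$ increase to a limit $T_*\le2L_0^{-18}<T$, which is arbitrarily small when $L_0$ is large. Let $m_0=6$. Put $m_{j+1}=m_j+1$ if $L_{j+1}\ge\ell(m_j+1)$, and $m_{j+1}=m_j$ otherwise. Then $L_j\ge\ell(m_j)$ for all $j$, and $m_j\to\infty$.

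We construct smooth solutions $u^j$, all on the same interval $[0,T]$, such that
\begin{equation}\label{induction}
 [u^j]_{m'(m_j)}\le e^{L_j^2},\qquad\nabla^2p^j\le T^{-2}-1/L_j,
\end{equation}
and such that $M^j(t,0)$ carries a layer of level $L_j$ from $t_j$. Lemma \ref{lemma_start} gives $u^0$. Given $u^j$, take the wave of Proposition \ref{prop_layer}. Since $L_j\ge2\gamma(m_j)$, we have $\eps_j\le\Lambda_j^{-\gamma(m_j)}$ and $e^{-L_j^4/2}\le\eps_j^{\gamma(m_j)}$. So case (a) of Proposition \ref{prop_wave} applies with $m_j,\Lambda_j,\eps_j$, and we let $u^{j+1}$ be the resulting solution. By part (i) of that proposition,
\[
 [u^{j+1}]_{m'(m_j+1)}\le e^{L_j^4}=e^{L_{j+1}^2},\qquad\nabla^2p^{j+1}\le T^{-2}-1/L_j+\Lambda_j^{-1}\le T^{-2}-1/L_{j+1}.
\]
By part (ii) and Lemma \ref{lemma_open}, $M^{j+1}(t,0)$ carries a layer of level $L_{j+1}$ from $t_{j+1}$, because $\eps_j^{1/2}\le e^{-C_0L_{j+1}}$. This completes the induction.

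\emph{Convergence.} Put $x_j(t)=\varphi^j(t,0)$. By part (ii) of Proposition \ref{prop_wave}, the curves $x_j$ converge uniformly to a curve $x$. By part (iii), $u^{j+1}-u^j=w_j'+w_j''$, where $\|w_j'\|_{m_j}\le\eps_j$ and $w_j''$ is supported in
\[
 \{(t,x')\,|\,t\ge t_j,\ |x'-x_j(t)|\le\Lambda_j^{-1}\}.
\]
By interpolation, $\|w_j''\|_{L^2\cap C^\alpha}\le C\eps_j^{1-\alpha-1/m_j}$ for $0\le\alpha<1$. Since $m_j\to\infty$, the sequence $u^j$ converges in $C([0,T];L^2\cap C^\alpha)$ for every $\alpha<1$. The limit $u$ is a weak solution with constant energy, and $x$ is one of its trajectories.

The series $\sum_jw_j'$ converges in $C([0,T];H^m)$ for every $m$. A compact set disjoint from $\{(t,x(t))\,|\,t\ge T_*\}$ meets only finitely many supports of the $w_j''$. This proves (i) of Theorem \ref{th_continuation}. For the same reason $u^j\to u$ in $C([0,t];H^\infty_\sigma)$ for every $t<T_*$. Hence $u_0^j:=u^j(0)$ converges in $H^\infty_\sigma$ to $u_0:=u(0)$, and $u$ is the classical solution on $[0,T_*)$. In particular $\Life(u_0)\ge T_*$, and $\Life(u_0^j)>T$ by construction.

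\emph{The singularity.} Let $t\in[T_*,T]$. By (L1) we have $|du^j(t,x_j(t))|\ge e^{L_j/2}$, and by \eqref{induction} $|d^2u^j|\le Ce^{L_j^2}$. Put $r_j=e^{-L_j^2}$. By Taylor's formula there is a point $x_j'$ with $|x_j'-x_j(t)|=r_j$ and
\[
 |u^j(t,x_j')-u^j(t,x_j(t))|\ge(e^{L_j/2}-C)\,r_j .
\]
On the other hand $\|u-u^j\|_{L^\infty}\le C\eps_j^{1/2}=o(r_j)$. So the difference quotients of $u(t)$ between $x_j'$ and $x_j(t)$ tend to infinity, while both points converge to $x(t)$. This proves (ii) of Theorem \ref{th_continuation}.

If $\Life(u_0)>T_*$, then by Theorem \ref{th_kato} the fields $u^j(T_*)$ would converge in $H^3\subseteq C^1$. Then $u(T_*)$ would be Lipschitz, contrary to what we have just shown. Hence $\Life(u_0)=T_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abc} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu: \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

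\bibitem{bkm} J. T. Beale, T. Kato, A. Majda: \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984), 61--66.

\bibitem{brenier} Y. Brenier: \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989), 225--255.

\bibitem{chen_hou} J. Chen, T. Y. Hou: \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis}, arXiv:2210.07191.

\bibitem{cheverry} C. Cheverry: \emph{Cascade of phases in turbulent flows}, Bull. Soc. Math. France 134 (2006), 33--82.

\bibitem{cmz} D. C\'ordoba, L. Mart\'inez-Zoroa: \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.

\bibitem{craik} A. D. D. Craik, W. O. Criminale: \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London A 406 (1986), 13--26.

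\bibitem{ebin_marsden} D. G. Ebin, J. Marsden: \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970), 102--163.

\bibitem{elgindi} T. M. Elgindi: \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021), 647--727.

\bibitem{egm} T. M. Elgindi, T.-E. Ghoul, N. Masmoudi: \emph{On the stability of self-similar blow-up for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Camb. J. Math. 9 (2021), 1035--1075.

\bibitem{himonas} A. Himonas, G. Misio{\l}ek: \emph{Non-uniform dependence on initial data of solutions to the Euler equations of hydrodynamics}, Comm. Math. Phys. 296 (2010), 285--301.

\bibitem{inci} H. Inci: \emph{On the regularity of the solution map of the incompressible Euler equation}, arXiv:1302.0209.

\bibitem{inci_lagr} H. Inci: \emph{On a Lagrangian formulation of the incompressible Euler equation}, arXiv:1301.5994.

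\bibitem{kato} T. Kato: \emph{Nonstationary flows of viscous and ideal fluids in $\R^3$}, J. Funct. Anal. 9 (1972), 296--305.

\bibitem{lifschitz} A. Lifschitz, E. Hameiri: \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A 3 (1991), 2644--2651.

\bibitem{merle} F. Merle: \emph{On uniqueness and continuation properties after blow-up time of self-similar solutions of nonlinear Schr\"odinger equation with critical exponent and critical mass}, Comm. Pure Appl. Math. 45 (1992), 203--254.

\bibitem{mrs} F. Merle, P. Rapha\"el, J. Szeftel: \emph{The instability of Bourgain--Wang solutions for the $L^2$ critical NLS}, Amer. J. Math. 135 (2013), 967--1017.

\bibitem{ohkitani} K. Ohkitani: \emph{Eigenvalue problems in three-dimensional Euler flows}, Phys. Fluids A 5 (1993), 2570--2572.

\bibitem{openai} OpenAI: \emph{Finite time blowup for the Euler equation}, preprint, 2026.

\bibitem{swz} F. Shao, D. Wei, Z. Zhang: \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.

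\bibitem{zheng} F. Zheng: \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.

\end{thebibliography}

\end{document}
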